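# Bodies of least drag in three-dimensional Stokes flow: non-degeneracy and partial analyticity of the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Pironneau's problem of finding the body of given volume with least drag in a Stokes flow in $\mathbb R^3$. We impose no symmetry, geometric constraint or perimeter penalty. We prove that every optimal body is the closure of its interior, and that a relatively open and dense part of its boundary is a real-analytic surface with constant wall shear. This part contains every point at which some blow-up of the body is a half-space. We also prove that the flow is non-degenerate, that the pressure has bounded mean oscillation, and that the vorticity is nowhere larger than on the wall.

## 1. Introduction

Let $\mathcal A$ be the set of divergence-free fields $v$ on $\mathbb R^3$ with $\nabla v\in L^2$ and $v-e_1\in L^6$. The Stokes drag of a measurable set $X$ is
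$$\mathcal D(X)=\inf\Big\{\int_{\mathbb R^3}|\nabla v|^2:\ v\in\mathcal A,\ v=0\text{ a.e. on }X\Big\}.$$
For $V>0$ we consider the problem
$$\text{minimize }\mathcal D(X)\text{ among measurable sets with }|X|=V.\tag{P}$$

### Previous results

Pironneau [P] showed that a smooth optimal body has constant wall shear. He and Bourot [B] proposed an axisymmetric candidate with two conical tips.

Rigorous work on shape optimization in viscous flow usually regularizes the problem. Garcke, Hinze, Kahle and Lam [GHKL], whose paper is our starting point, use a perimeter penalty, a diffuse interface and a porous medium. Bucur, Chambolle, Giacomini and Nahon [BCGN] treat Navier slip with a control on surface area.

For (P) itself, the best known result is due to De Philippis, Hirsch and Nahon [DHN]: the velocity around an optimal body is Lipschitz. They state that any precise description of the boundary remains open. Lamboley and Nahon [LN] obtained boundary regularity for a related planar fourth-order problem, using a two-dimensional monotonicity formula.

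There are two obstacles to following the Alt–Caffarelli theory [AC]. First, the Stokes system has no comparison principle, and no monotonicity formula is known in three dimensions. Second, non-degeneracy can fail for local minimizers, because a small flux can travel through an arbitrarily thin channel; see [DHN].

### The result

Call $x\in\partial K$ *regular* if $(K-x)/r_k$ converges locally in measure to a half-space for some sequence $r_k\to0$.

**Theorem 1.** *Problem (P) has a solution. Every solution agrees, up to a null set, with a compact set $K$ whose flow $u$ is Lipschitz. Put $\Omega=\mathbb R^3\setminus K$ and $\Lambda=\mathcal D(K)/(3V)$, and let $p$ be the pressure.*

**(a)** *$\Omega$ is connected, $K$ is the closure of its interior, and $\partial K$ has upper Minkowski dimension less than $3$. There are $c,C,\sigma,r_0>0$ such that, for $x\in\partial K$ and $r\le r_0$,*
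$$\sup_{B_r(x)}|u|\ge cr,\qquad \inf_{a\in\mathbb R}\int_{\Omega\cap B_r(x)}e^{\sigma|p-a|}\le Cr^3 .$$

**(b)** *Near every regular point, $K$ is one side of a real-analytic surface. The functions $u$ and $p$ are analytic up to this surface, and $|\partial_\nu u|^2=\Lambda$ on it.*

**(c)** *The regular points are relatively open and dense in $\partial K$. More precisely, if $y\in K$ and $0<s=\operatorname{dist}(y,\Omega)\le r_0$, there is $x\in\partial K\cap B_{Cs}(y)$ such that all points of $\partial K\cap B_{cs}(x)$ are regular.*

**(d)** *$|\operatorname{curl}u|^2\le\Lambda$ in $\Omega$, with equality on the regular boundary.*

Statements (a)–(d) are new. Existence is a standard concentration-compactness argument, and the Lipschitz bound is due to [DHN]; we include short proofs of both. Since $u$ is Lipschitz, the theorem also covers the version of (P) for compact sets in which no-slip is imposed quasi-everywhere.

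The conjectured optimizer has two singular points, so full regularity is not expected. We do not prove that the singular set is finite or has zero area, nor that $K$ is axisymmetric. We do not treat positive Reynolds number.

The proof has three parts.

1. Section 3 rules out thin channels by a global argument. A long channel forces a large pressure difference, and a large pressure difference makes it profitable to drill through the body.
2. Section 4 proves that flat boundaries are analytic, by excess decay in the style of De Giorgi.
3. Sections 5 and 6 produce flat points. The main competitor erodes the body along a quadrature domain.

### Notation and standard tools

Constants may depend on $u$. We write $\langle f\rangle_B$ for an average, $x=(x',x_3)$, and $B_r^+=B_r\cap\{x_3>0\}$. We use the standard interior and flat-boundary estimates for the Stokes system, and the following facts.

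* *Divergence correction* [ADM]. On a John domain $G$, every $f\in L^2$ with zero mean equals $\operatorname{div}b$ for some $b\in H_0^1(G)$ with $\|\nabla b\|_2\le C\|f\|_2$. Here $C$ depends only on the John constant. In particular it is uniform over uniformly bi-Lipschitz images of half-balls.
* *De Giorgi's theorem* [AFP]. If a set of finite perimeter in a ball has neither zero nor full measure, it blows up to a half-space at some point.
* *Polar sets* [AG]. A nonnegative harmonic function defined off a relatively closed polar subset of a ball in $\mathbb R^3$ extends to a superharmonic function. It therefore lies in $L^q_{\rm loc}$ for $q<3$. Smooth curves are polar, and closed polar sets do not disconnect a ball.

## 2. Existence and blow-ups

Let $S$ be the infimum in (P) for $V=1$. It is positive by Sobolev's inequality. By scaling,
$$\int|\nabla v|^2\ge S\,|\{v=0\}|^{1/3}\qquad(v\in\mathcal A).\tag{2.1}$$

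**Existence.** Take $u_k=e_1+w_k\in\mathcal A$ with zero sets $X_k$ of measure $1$ and with energies tending to $S$. The functions $f_k=(|w_k|-\frac12)_+$ are bounded in $H^1(\mathbb R^3)$. For each unit lattice cube $Q$ we have $|X_k\cap Q|^{1/3}\le C\|f_k\|_{H^1(Q)}^2$. Summation gives $\max_Q|X_k\cap Q|\ge c$.

After translating and extracting, $u_k\to u$ weakly and a.e., and
$$t=\lim_{R\to\infty}\lim_k|X_k\cap B_R|>0,\qquad |\{u=0\}|\ge t.$$
Cut $w_k$ off inside $B_R$ and correct the divergence in $B_{2R}\setminus B_R$. The resulting field equals $w_k$ outside $B_{2R}$, and its gradient has $L^2$ norm at most
$$\|\nabla w_k\|_{L^2(\mathbb R^3\setminus B_R)}+CR^{-1}\|w_k\|_{L^2(B_{2R}\setminus B_R)}.$$
The last term vanishes as $k\to\infty$ and then $R\to\infty$. By (2.1),
$$S\ge\int|\nabla u|^2+S(1-t)^{1/3}\ge S\big(t^{1/3}+(1-t)^{1/3}\big).$$
Hence $t=1$ and $u$ is optimal.

From now on $u$ is the flow of an arbitrary solution of (P), rescaled so that $\Lambda=1$. By (2.1), its zero set has measure exactly $V$. Also by (2.1), there is $\kappa_0\geq1$ such that, for $v\in\mathcal A$ and $\delta\in\mathbb R$,
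$$|\{v=0\}|\ge V+\delta\quad\Longrightarrow\quad\int|\nabla v|^2-\int|\nabla u|^2\ge\delta-\kappa_0\delta^2.\tag{2.2}$$

**Lipschitz bound** (after [DHN]). Fix a centre. Let $A_r$ be the mean of $\nabla u$ on $B_r$, let $D_r=\langle|\nabla u-A_r|^2\rangle_{B_r}^{1/2}$, and let $\theta_r$ be the density of $\{u=0\}$ in $B_r$. Comparing $u$ with the Stokes solution that has the same values on $\partial B_r$, we get, for a fixed small $\eta$,
$$D_{\eta r}\le\tfrac14D_r+C\theta_r^{1/2}.$$
Since $\nabla u=0$ a.e. on $\{u=0\}$, we have $\theta_r^{1/2}\le\min(1,D_r/|A_r|)$. Thus $D_r$ is bounded for $r=\eta^j$, and $D_{\eta r}\le D_r/2$ whenever $|A_r|\ge4C$. As $|A_{\eta r}-A_r|\le C'D_r$, the means stay bounded. So $u$ is Lipschitz, with some constant $L$.

### A class stable under rescaling

Let $\mathcal M(\kappa)$ consist of the $L$-Lipschitz divergence-free fields $W$ on $\mathbb R^3$ with the following property. If $B$ is a ball, $W'\in W+H^1_0(B)$ is divergence-free, and $|\{W'=0\}\cap B|\ge|\{W=0\}\cap B|+\delta$, then
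$$\int_B|\nabla W'|^2-\int_B|\nabla W|^2\ge\delta-\kappa\delta^2 .$$
In particular, $W$ minimizes
$$J(W;B)=\int_B\big(|\nabla W|^2+1_{\{W\ne0\}}\big)$$
up to the error $\kappa|B|^2$. We have $u\in\mathcal M(\kappa_0)$. If $W\in\mathcal M(\kappa)$, then $W_{x,r}=W(x+r\,\cdot)/r$ belongs to $\mathcal M(\kappa r^3)$.

Let $K_W$ be the support of the measure $1_{\{W=0\}}dx$. It is a closed subset of $\{W=0\}$ and differs from it by a null set. Put
$$\Omega_W=\mathbb R^3\setminus K_W,\qquad d_W=\operatorname{dist}(\cdot,K_W),\qquad\omega_W=\operatorname{curl}W.$$
Subscripts are dropped when the field is clear. Note that $\omega=0$ a.e. on $K$.

For a bounded open set $O$, the *Stokes replacement* $v$ of $W$ minimizes the Dirichlet integral among perturbations of $W$ by the $H^1$-closure of the divergence-free fields in $C_c^\infty(O)$. Its curl is harmonic in $O$. By orthogonality and minimality,
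$$\int_O|\operatorname{curl}v-\omega|^2=\int_O|\nabla(v-W)|^2\le|K\cap O|+\kappa|K\cap O|^2.\tag{2.3}$$
Taking $O\subset\Omega$ shows that $\Delta W=\nabla p$ in $\Omega$ for a single-valued harmonic function $p$. Interior estimates give
$$|W|\le Ld,\qquad d\,(|\nabla^2W|+|\nabla p|)\le C.\tag{2.4}$$

The set $K=K_u$ is compact, because $u\to e_1$ uniformly at infinity. If $\Omega$ had a bounded component, setting $u=0$ there would contradict (2.1). Thus $\Omega$ is connected.

**Lemma 2.** *Let $W_k\in\mathcal M(\kappa_k)$ with $\kappa_k\to0$, and suppose $W_k\to W$ locally uniformly. Then $W\in\mathcal M(0)$, $\nabla W_k\to\nabla W$ in $L^2_{\rm loc}$, and $1_{K_{W_k}}\to1_{K_W}$ in $L^1_{\rm loc}$.*

*Proof.* Let $W'$ be a competitor for $W$ in $B_R$. Join it to $W_k$ by a cutoff in $B_{R+s}\setminus B_R$, and correct the divergence in this shell. The correction tends to $0$ in $H^1$. Hence
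$$\limsup_kJ(W_k;B_R)\le J(W';B_R)+C_Rs.$$
Let $s\to0$. Both terms of $J$ are lower semicontinuous, so $W$ is minimizing. The choice $W'=W$ shows that both terms converge, which gives the strong convergences. ∎

**Lemma 3.** *We have $\langle|\nabla W|^2\rangle_{B_{d(x)/100}(x)}\ge c$ for all $x\in\Omega_W$ if $W\in\mathcal M(0)$ and $K_W\neq\emptyset$. The same holds for $W=u$ and $x$ in a fixed bounded subset of $\Omega$.*

*Proof.* For $u$, the bound is clear where $d$ is bounded below, since $u$ is analytic and nonconstant in $\Omega$. So a failure yields, after rescaling, a sequence as in Lemma 2 with $d_{W_k}(0)=1$ and $\nabla W_k\to0$ in $L^2(B_{1/100})$. The limit is analytic in $B_1$, hence constant there. It vanishes at a point of $\partial B_1$, so $B_1\subset K_W$. This contradicts $1_{K_{W_k}}\to1_{K_W}$. ∎

## 3. The pressure and non-degeneracy

Fix $R\ge10$ with $K\subset B_R$. Let $\mathcal Q$ be a dyadic Whitney decomposition of $\Omega$, with $\operatorname{diam}Q\le\operatorname{dist}(Q,K)\le4\operatorname{diam}Q$. Let $x_Q$ be the centre of $Q$, and put $p_Q=p(x_Q)$. Write $Q\sim Q'$ if two cubes touch. By (2.4), $|p-p_Q|\le C$ on $Q$ and its neighbours.

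**Lemma 4.** *There is $\sigma>0$ with the following property. Let $\phi\ge0$ be bounded and locally Lipschitz in $\Omega$, vanish outside $B_{10R}$, and have $d|\nabla\phi|$ bounded. Then, for every $a\in\mathbb R$,*
$$\int_\Omega\phi\,e^{-\sigma|p-a|}\le C\int_\Omega d|\nabla\phi|,\tag{3.1}$$
$$\int_\Omega\phi\,e^{\pm\sigma p}\le C\int_\Omega e^{\pm\sigma p}\,d|\nabla\phi|,\tag{3.2}$$
$$\int_\Omega\phi\le C\int_\Omega(1+|p-a|)\,d|\nabla\phi|.\tag{3.3}$$

*Proof.* Let $F(s)=e^{-\sigma|s-t|}$, let $G$ be any primitive of $F$, and put
$$Y=\tfrac12F(p)\nabla|u|^2-G(p)u.$$
Since $\Delta u=\nabla p$ and $\operatorname{div}u=0$, the terms containing $u\cdot\nabla p$ cancel:
$$\operatorname{div}Y=F(p)|\nabla u|^2+\tfrac12\nabla(F(p))\cdot\nabla|u|^2 .$$
By (2.4), the field $\phi Y$, extended by zero, is Lipschitz with compact support. Its divergence therefore integrates to zero, and
$$\int_\Omega\phi F(p)|\nabla u|^2\le C\sigma\int_\Omega\phi F(p)+C\int_\Omega\big(F(p)+|G(p)|\big)d|\nabla\phi|.$$
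For $f\ge0$, Lemma 3 and Poincaré's inequality give $\int_Qf\le C\int_Q(f|\nabla u|^2+d|\nabla f|)$ on each cube that meets $B_{10R}$. Apply this to $f=\phi F(p)$, sum over the cubes, and fix $\sigma$ small. We obtain
$$\int_\Omega\phi F(p)\le C\int_\Omega\big(F(p)+|G(p)|\big)d|\nabla\phi|.$$

With $G(-\infty)=0$ we have $F+G\le C\min(1,e^{\sigma(s-t)})$. This gives (3.1). Multiplying by $e^{\sigma t}$ and letting $t\to\infty$ gives (3.2) with the plus sign. The minus sign is symmetric. For (3.3), choose $G(a)=0$ and integrate over $t\in\mathbb R$. ∎

Let $\mu_\pm=e^{\pm\sigma p}1_{\Omega\cap B_{10R}}\,dx$. These measures are finite, by (3.2) with $\phi=1$ near $K$. Define
$$H(x,r)=r^{-6}\mu_+(B_r(x))\,\mu_-(B_r(x)).$$

**Proposition 5.** *$H$ is bounded on $K\times(0,\infty)$.*

*Proof.* Fix $r_1>0$ and let $(x,r)$ maximize $H$ on $K\times[r_1,\infty)$. We bound $H(x,r)$ independently of $r_1$. Since $H\le Cr^{-6}$, we may assume $r<1$.

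**Step 1: two large cubes.** Maximality gives
$$\mu_\pm(B_{\lambda r}(x))\le\lambda^6\mu_\pm(B_r(x))\qquad(\lambda\ge1).\tag{3.4}$$
By (3.2), $\mu_\pm(B_r(x))\le Cr^{-1}\int_{B_{2r}(x)}d(y)\,\mathrm d\mu_\pm(y)$. By (3.4), the part of this integral where $d<cr$ can be absorbed, for small $c$. So there are cubes $Q_\pm\subset B_{4r}(x)$, of size comparable to $r$, such that
$$\mu_\pm(B_r(x))\le Cr^3e^{\pm\sigma p_\pm},\qquad p_\pm=p_{Q_\pm}.$$
Put $P=p_+-p_-$. Then $H(x,r)\le Ce^{\sigma P}$, so it suffices to bound $P$. We assume that $P$ is large.

Call a cube *inner* if it lies in $B_{5R}$, and *outer* otherwise. Let $\mathcal S$ be a family of inner cubes with $|x_Q-x|\le\lambda r$ and total volume at most $Mr^3$, where $\lambda,M\ge1$. By (3.4),
$$\sum_{Q\in\mathcal S}e^{\sigma|p_Q-p_+|}|Q|\le C\lambda^6e^{\sigma P}r^3.$$
Splitting the cubes according to whether $|p_Q-p_+|$ exceeds a large multiple of $P+\log\lambda$, we get
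$$\sum_{Q\in\mathcal S}(1+|p_Q-p_+|)^2|Q|\le C(P+\log\lambda)^2Mr^3.\tag{3.5}$$

**Step 2: a resistance bound.** Give the edge $Q\sim Q'$ the conductance $c_{QQ'}=|Q|+|Q'|$, and let
$$\mathcal E(f)=\sum_{\rm edges}c_{QQ'}\big(f(Q)-f(Q')\big)^2.$$
We claim that every $f:\mathcal Q\to\mathbb R$ satisfies
$$|f(Q_+)-f(Q_-)|^2\le CPr^{-3}\mathcal E(f).\tag{3.6}$$

Only finitely many outer cubes touch inner cubes. The graph is connected, so $f$ oscillates by at most $C\mathcal E(f)^{1/2}$ on them. After subtracting a constant and truncating, it is therefore enough to prove the following. If $0\le f\le1$, $f=0$ on outer cubes, and $f=1$ on one of $Q_\pm$, then $\epsilon:=\mathcal E(f)/r^3\ge c/P$.

We may assume $\epsilon\le1$. For a large constant $N$ and $k\ge1$, set
$$M=N(1+P^2\epsilon),\qquad\lambda_k=16^{k+1}MP,$$
$$\mathcal S_k=\{Q:\ f(Q)>2^{-k},\ |x_Q-x|\le\lambda_kr\},\qquad n_k=r^{-3}\sum_{Q\in\mathcal S_k}|Q|.$$
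We show that $n_k\le16^kM$ by downward induction. This holds for large $k$, since $n_k\le Cr^{-3}$. Suppose it holds for $k+1$, and put
$$g_k(Q)=\min\{1,(2^{k+1}f(Q)-1)_+\}\cdot\min\Big\{1,\Big(2-\frac{|x_Q-x|}{\lambda_kr}\Big)_+\Big\}.$$
Then $g_k=1$ on $\mathcal S_k$ and $g_k=0$ off $\mathcal S_{k+1}$. Cubes of $\mathcal S_{k+1}$ have side at most $n_{k+1}^{1/3}r$. Hence
$$r^{-3}\mathcal E(g_k)\le C\big(4^k\epsilon+n_{k+1}^{5/3}\lambda_k^{-2}\big)\le\frac{C4^kM}{NP^2}.\tag{3.7}$$

Let $\phi_k$ interpolate $g_k$ by a Whitney partition of unity. On $Q$ we have $d|\nabla\phi_k|\le C\sum_{Q'\sim Q}|g_k(Q)-g_k(Q')|$. Apply (3.3) with $a=p_+$, then Cauchy–Schwarz, (3.5) and (3.7). Since $M\le 2NP^2$, this yields
$$n_k\le C(P+\log\lambda_{k+1})\,4^k\sqrt M\cdot\frac{2^k\sqrt M}{\sqrt N\,P}\le\frac{C(k+\log N)}{\sqrt N}\,8^kM .$$
This is at most $16^kM$ when $N$ is large, which completes the induction.

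Finally apply (3.1) to $\phi_1$, taking for $a$ the value $p_\pm$ of the cube where $f=1$. We get
$$c\le n_2^{1/2}\big(r^{-3}\mathcal E(g_1)\big)^{1/2}\le C(1+P^2\epsilon)/P.$$
Since $P$ is large, $\epsilon\ge c/P$. This proves (3.6).

**Step 3: drilling through the body.** We use Thomson's principle (see [LP]). Consider finitely supported unit flows $j$ from $Q_+$ to $Q_-$, with $\|j\|^2=\sum j_{QQ'}^2/c_{QQ'}$. The element $j^*$ of least norm in their closure is orthogonal to all cycles. Therefore $j^*_{QQ'}=c_{QQ'}(f(Q)-f(Q'))$ for some $f$, and
$$\|j^*\|^2=\mathcal E(f)=f(Q_+)-f(Q_-).$$
By (3.6), some finitely supported unit flow has $\|j\|^2\le CPr^{-3}$.

Let $\psi_Q$ be the uniform probability density on the ball inscribed in $Q$. For each edge, solve $\operatorname{div}v_{QQ'}=\psi_Q-\psi_{Q'}$ with zero boundary values in the union of the two slightly enlarged cubes, with $\int|\nabla v_{QQ'}|^2\le C/c_{QQ'}$. These supports have bounded overlap. So $v=\sum j_{QQ'}v_{QQ'}$ has compact support in $\Omega$ and satisfies
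$$\operatorname{div}v=\psi_{Q_+}-\psi_{Q_-},\qquad\int|\nabla v|^2\le CPr^{-3},\qquad\int\nabla u:\nabla v=\int p\operatorname{div}v=P.$$

Choose $v'\in H^1_0(B_{4r}(x))$ with the same divergence and $\int|\nabla v'|^2\le Cr^{-3}$. Then $|\int\nabla u:\nabla v'|\le C$. The field $u-t(v-v')$ lies in $\mathcal A$ and vanishes on $K\setminus B_{4r}(x)$. For $t>0$, (2.2) gives
$$-Cr^3\le-2t(P-C)+Ct^2Pr^{-3}.$$
Taking $t=cr^3$ with $c$ small, we conclude that $P\le C$. ∎

**Proposition 6.** *There is $c_0>0$ such that $\sup_{B_r(x)}|u|\ge c_0r$ for all $x\in\overline\Omega$ and $r\le1$.*

*Proof.* For $x\in K$ put $h(x,r)=r^{-1}\sup_{B_r(x)}d$. Inequality (3.2) and Cauchy–Schwarz give, respectively,
$$H(x,r/2)\le Ch(x,r)^2H(x,r),\qquad h(x,r)^6\le CH(x,2r).\tag{3.8}$$
Thus $H(x,r/4)\le CH(x,r)^{4/3}$.

Suppose $x\in\partial K$ and $H(x,r)$ is very small. Take $y\in\Omega$ close to $x$, with a nearest point $\bar x\in K\cap B_{r/2}(x)$. Then $H(\bar x,r/2)$ is small too, so $H(\bar x,4^{-k}r/2)\to0$. But $h(\bar x,s)=1$ for $s\le d(y)$, which contradicts (3.8).

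Hence $H(x,r)\ge c$ for $x\in\partial K$ and $r\le1$. By (3.8) and Proposition 5, $h(x,r)\ge c$. It follows that $|\Omega\cap B_r(x)|\ge cr^3$ for all $x\in\overline\Omega$ and $r\le 1$.

If the proposition failed along $(x_k,r_k)$, then necessarily $r_k\to0$, and $u_{x_k,r_k}\to0$ on $B_1$. Lemma 2 would contradict this density bound. ∎

Let $\mathcal N(\kappa)$ be the set of $W\in\mathcal M(\kappa)$ such that
$$\sup_{B_r(x)}|W|\ge c_0r\qquad\text{whenever }x\in\overline{\Omega_W},\ \kappa r^3\le1.\tag{3.9}$$
Then $u_{x,r}\in\mathcal N(\kappa_0r^3)$, and (3.9) passes to the limits in Lemma 2.

By (3.9) and the Lipschitz bound, each such ball contains a ball of comparable radius in $\Omega_W$. Thus $\partial K_W$ is porous. The usual subdivision argument gives $\gamma>0$ with
$$|\{y\in B_r(x):\operatorname{dist}(y,\partial K_W)\le sr\}|\le Cs^\gamma r^3\qquad(\kappa r^3\le1).\tag{3.10}$$
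In particular $|\partial K_W|=0$. Every ball centred on $K_W$ meets $K_W$ in positive measure, so $K_W$ is the closure of its interior.

The pressure estimate in Theorem 1(a) follows from Proposition 5 by choosing $e^{2\sigma a}=\mu_+(B_r(x))/\mu_-(B_r(x))$. **This proves (a).**

## 4. Flat boundaries are analytic

A *frame* is an orthonormal pair $(e,\nu)$. Its *wall flow* is $x\mapsto(x\cdot\nu)_+e$.

**Theorem 7.** *There is $\epsilon_0>0$ with the following property. If $W\in\mathcal N(\epsilon_0)$ is uniformly $\epsilon_0$-close to a wall flow on $B_1$, then in $B_{1/4}$ the set $K_W$ is one side of an analytic graph. Moreover $W$ and $p$ are analytic up to the graph, and $|\nabla W|=1$ on it.*

Define the excess
$$E(x,r;e,\nu)=r^{-3}\int_{\Omega\cap B_r(x)}|\nabla W-e\otimes\nu|^2.$$
For $A=e\otimes\nu$, every Sobolev field satisfies
$$|\nabla W|^2+1_{\{W\ne0\}}=|\nabla W-A|^2\,1_{\{W\ne0\}}+2A:\nabla W\quad\text{a.e.}\tag{4.1}$$
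The integral of the last term depends only on boundary values. So minimizing $J$ is the same as minimizing the excess.

**Lemma 8.** *For every small $\tau>0$ there is $\delta>0$ with the following property. Let $W\in\mathcal N(\kappa)$, $\kappa r^3\le1$ and $x\in K$. Suppose that*
$$W\cdot e\ge-r/10\ \text{ in }B_r(x),\qquad E(x,r;e,\nu)\le\delta.$$
*Then for some $b\ge0$, writing $t=(y-x)\cdot\nu$,*
$$|W(y)-(t-b)_+e|\le\tau r\quad\text{in }B_{r/2}(x).$$
*Points of $B_{r/4}(x)$ with $t<b-C\tau r$ are interior to $K$, and those with $t>b+\tau r$ lie in $\Omega$. In particular $b\le C\tau r$ if $x\in\partial K$.*

*Proof.* Take $x=0$ and $r=1$, and consider a uniform limit $W$ of such fields as $\delta\to0$. In $B_1$ it satisfies $\nabla W=1_{\{W\ne0\}}e\otimes\nu$ and $W(0)=0$. Hence $W=f(t)e$ with $f'=1_{\{f\ne0\}}$.

The zero set of $f$ is an interval containing $0$. Since $f\ge-1/10$ on $(-1,1)$, this interval contains $[-9/10,0]$. So $f=(t-b)_+$ for $|t|<1/2$, and the first assertion follows by compactness. The others follow from it and (3.9). ∎

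**Lemma 9 (excess decay).** *There is $C_*$ such that, for every small $\eta>0$, the following holds for some $\epsilon>0$. Suppose $W\in\mathcal N(\kappa)$, $0\in\partial K$, $W\cdot e\ge-1/10$ in $B_1$, and*
$$E:=E(0,1;e,\nu)\le\epsilon,\qquad\kappa\le\epsilon E.$$
*Then some frame $(e',\nu')$ within distance $C_*\sqrt E$ of $(e,\nu)$ satisfies $E(0,\eta;e',\nu')\le C_*\eta^2E$.*

*Proof.* Take counterexamples $W_k$ with $\epsilon\to0$. Rotate the frame to $(e_1,e_3)$ and dilate $B_1$ to $B_{20}$. Put $A=e_1\otimes e_3$ and
$$E_k=\int_{\Omega_k\cap B_{20}}|\nabla W_k-A|^2>0.$$
By Lemma 8, $W_k\to(x_3)_+e_1$ uniformly on $B_{10}$. Moreover there are $\epsilon_k\to0$ such that, within $B_5$,
$$\{x_3>\epsilon_k\}\subset\Omega_k\subset\{x_3>-\epsilon_k\}.$$

**Step 1: a Lipschitz envelope of the fluid.** Define
$$g_k(x')=\inf\{y_3+|x'-y'|:\ y\in\Omega_k\cap B_4\},\qquad D_k=\{x_3>g_k(x')\}.$$
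Then $g_k$ is $1$-Lipschitz, $|g_k|\le\epsilon_k$ for $|x'|\le3$, and $\Omega_k\cap B_4\subset D_k$. We claim that
$$|D_k\cap K_k\cap B_2|\le CE_k.\tag{4.2}$$

Fix a small $\tau$ and the corresponding $\delta$. Suppose $x\in K_k\cap B_2$ has $E(x,r;e_1,e_3)\le\delta$ for all $r\le1$. Lemma 8 applies at $r=1$, and its conclusion provides the one-sided hypothesis at $r/2$. So it applies at every dyadic scale.

Consequently the cone $\{y:x_3-y_3>|x'-y'|\}$ does not meet $\Omega_k$ within $B_{1/4}(x)$. The rest of this cone lies below height $-\epsilon_k$. Therefore $x\notin D_k$. The weak $(1,1)$ maximal inequality now gives (4.2).

Translate vertically by $o(1)$ so that $g_k$ has zero mean on the unit disc. Set
$$w_k=W_k-x_3e_1,\qquad\Psi_k(x)=x+g_k(x')e_3,\qquad z_k=E_k^{-1/2}\,w_k\circ\Psi_k .$$
The trace of $z_k$ on $\{x_3=0\}$ is $-E_k^{-1/2}g_ke_1$. By (4.2) and Poincaré's inequality, $z_k$ is bounded in
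$$\mathcal V=\{z\in H^1(B_1^+;\mathbb R^3):\ z_2=z_3=0\text{ on }\{x_3=0\}\}.$$
Let $z\in\mathcal V$ be a weak limit; the convergence is strong in $L^2$. By interior estimates, $E_k^{-1/2}w_k\to z$ smoothly on compact subsets of $B_1^+$. In particular $\operatorname{div}z=0$ and $\|\nabla z\|_2\le1$.

**Step 2: minimality and strong convergence.** Let $\mu$ be a weak limit of the measures $|\nabla z_k|^2dx$. Choose $s\in(\frac12,\frac34)$ with $\mu(\partial B_s)=0$. Let $\varphi\in\mathcal V$ be divergence-free and vanish outside $B_{1/2}$. We claim that
$$\limsup_kE_k^{-1}\int_{\Omega_k\cap B_s}|\nabla w_k|^2\le\int_{B_s^+}|\nabla(z+\varphi)|^2.\tag{4.3}$$

Take a smooth $\tilde z\in\mathcal V$, a small $t>0$, and a cutoff $\chi$ equal to $1$ on $B_s$ and supported in $B_{s+t}$, with $|\nabla\chi|\le2/t$. Define
$$z_k^*=(1-\chi)z_k+\chi\tilde z,\qquad\Psi_k^*(x)=x+\big[(1-\chi(x))g_k(x')-\chi(x)\sqrt{E_k}\,\tilde z_1(x',0)\big]e_3 .$$
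For large $k$, the maps $\Psi_k^*$ are bi-Lipschitz with an absolute constant. They equal $\Psi_k$ outside $B_{s+t}$ and tend to the identity in $C^1(B_s)$.

On $G_k=\Psi_k^*(B_{s+t}^+)$ set
$$W_k^*(y)=y_3e_1+\sqrt{E_k}\,z_k^*\big((\Psi_k^*)^{-1}(y)\big).$$
This field vanishes on the image of $\{x_3=0\}$. Extend it by $0$ on the image of the lower half of $B_{s+t}$, and by $W_k$ elsewhere. The result is in $H^1_{\rm loc}$. Its divergence vanishes outside $G_k$ and has zero integral. Changing variables, we find
$$\limsup_kE_k^{-1}\int_{G_k}|\nabla W_k^*-A|^2\le\int_{B_s^+}|\nabla\tilde z|^2+C\beta,$$
$$\limsup_kE_k^{-1}\int_{G_k}|\operatorname{div}W_k^*|^2\le\int_{B_s^+}|\operatorname{div}\tilde z|^2+C\beta,$$
where
$$\beta=\mu(\overline B_{s+t}\setminus B_s)+\int_{B_{s+t}^+\setminus B_s}\big(|\nabla\tilde z|^2+t^{-2}|\tilde z-z|^2\big).$$

Correct the divergence within $G_k$, and compare the result with $W_k$ using (4.1). The error in minimality is $O(\kappa_k)=o(E_k)$. Letting $k\to\infty$, then $\tilde z\to z+\varphi$ in $H^1$, and then $t\to0$, we obtain (4.3).

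By Fatou's lemma, the lower limit of the same sequence is at least $\int_{B_s^+}|\nabla z|^2$. So $z$ minimizes the Dirichlet integral under all these perturbations. The case $\varphi=0$ also gives
$$E_k^{-1/2}1_{\Omega_k}\nabla w_k\to1_{\{x_3>0\}}\nabla z\quad\text{in }L^2(B_s).\tag{4.4}$$

**Step 3: the linear problem.** By minimality, $z$ is a weak solution in $B_{1/2}^+$ of
$$\Delta z=\nabla q,\quad\operatorname{div}z=0,\qquad z_2=z_3=\partial_3z_1=0\ \text{ on }\{x_3=0\}.\tag{4.5}$$
Tangential difference quotients preserve this problem. The Caccioppoli inequality and the bound $\|q-\langle q\rangle\|_2\le C\|\nabla z\|_2$ therefore control all tangential derivatives of $\nabla z$ and $q$. Normal derivatives are recovered from
$$\partial_3z_3=-\partial_1z_1-\partial_2z_2,\qquad\partial_3q=\Delta z_3,\qquad\partial_{33}z_i=\partial_iq-\partial_{11}z_i-\partial_{22}z_i\quad(i=1,2).$$
Thus
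$$\sup_{B_{1/4}^+}\big(|\nabla z|+|\nabla^2z|+|\nabla q|\big)\le C\|\nabla z\|_{L^2(B_{1/2}^+)}.\tag{4.6}$$

By (4.5), $\nabla z(0)=\dot e\otimes e_3+e_1\otimes\dot\nu$ for vectors satisfying
$$\dot e\cdot e_1=0,\qquad\dot\nu\cdot e_3=0,\qquad\dot e\cdot e_3+e_1\cdot\dot\nu=0.$$
These conditions say exactly that $(\dot e,\dot\nu)$ is tangent to the manifold of frames. So there are frames $(e_k',\nu_k')$ within $C\sqrt{E_k}$ of $(e_1,e_3)$ such that
$$e_k'\otimes\nu_k'=A+\sqrt{E_k}\,\nabla z(0)+O(E_k).$$
By (4.4) and (4.6), their excess in $B_{40\eta}$ is at most $C\eta^2E_k$ for large $k$. This ball contains the ball of radius $20\eta$ about the original centre. For $C_*$ large we have a contradiction. ∎

*Proof of Theorem 7.* Let the wall flow be $(x_3)_+e_1$. By Lemma 2, the excess in $B_1$ tends to $0$ with $\epsilon_0$. By (3.9), $\partial K\cap B_{1/2}$ lies in a thin strip about $\{x_3=0\}$, with $K$ below it and $\Omega$ above it.

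Fix $\eta$ with $C_*\eta\le\frac12$. For $x\in\partial K\cap B_{1/2}$, iterate on the radii $r_j=\eta^j/4$, writing $E_j$ for the excess in the current frame. If $\kappa r_j^3\le\epsilon E_j$, apply Lemma 9. Otherwise keep the frame, so that $E_{j+1}\le\eta^{-3}\epsilon^{-1}\kappa r_j^3$. For a large fixed $N$, the quantity $E_j+N\kappa r_j^3$ is multiplied by at most $\eta$ at each step. Lemma 8 with $\tau\ll\eta$ supplies the one-sided hypothesis for the next step.

The frames therefore converge to a frame $(e_x,\nu_x)$ near $(e_1,e_3)$, and
$$E(x,r;e_x,\nu_x)\le\epsilon_1^2\,r\qquad(r\le1/4),$$
where $\epsilon_1\to0$ as $\epsilon_0\to0$.

Lemma 8, applied at every scale, gives an upward cone in $\Omega$ and a downward cone in $K$ at each such $x$. Hence $\partial K$ is a Lipschitz graph in $B_{3/8}$. Interior estimates give $|\nabla^2W|+|\nabla p|\le C\epsilon_1d^{-1/2}$ near the graph. So $\nabla W-A$ and $p$, after subtracting a constant from $p$, are small in $C^{0,1/2}$ up to the graph. On the graph, $\nabla W(x)=e_x\otimes\nu_x$ has norm $1$.

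For higher regularity we use the partial hodograph method of [KNS]. The map $y=(x',W_1(x))$ is a $C^{1,1/2}$ diffeomorphism that flattens the graph. Put $Z(y)=W(x)-x_3e_1$ and $q(y)=p(x)$. Then
$$x=y-Z_1e_3,\qquad\nabla_xW=A+\nabla Z\,(I-e_3\otimes\nabla Z_1)^{-1}.$$
The Stokes system and the boundary conditions $W=0$, $|\nabla W|=1$ become
$$\operatorname{div}(\nabla Z-qI+F)=0,\quad\operatorname{div}Z=F_0\quad(y_3>0),$$
$$Z_2=Z_3=0,\quad\partial_3Z_1=F_1\quad(y_3=0).$$
Here $F,F_0,F_1$ are analytic functions of $(\nabla Z,q)$ that vanish to second order at $0$.

The linear part is (4.5). Estimate (4.6) and Campanato's method, as in [GM], give its $C^{1,1/2}\times C^{0,1/2}$ Schauder estimate with data $F,F_0,F_1$ in $C^{0,1/2}$. Apply this estimate to tangential difference quotients, absorbing the nonlinear terms by smallness. Recover the normal derivatives from the equations. This gives $Z\in C^{2,1/2}$ and $q\in C^{1,1/2}$.

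The Stokes system is elliptic in the Agmon–Douglis–Nirenberg sense. The boundary conditions in (4.5) are complementing: the energy identity shows that a decaying solution $e^{i\xi\cdot x'}(z(x_3),q(x_3))$ with $\xi\ne0$ vanishes. Both properties persist under small perturbations. Solutions of this regularity to analytic elliptic systems with analytic complementing boundary conditions are analytic up to the boundary [M, §§6.7–6.8]. Hence $Z$, $q$ and the graph $x_3=-Z_1(x',0)$ are analytic. ∎

**Lemma 10.** *Let $W\in\mathcal M(0)$.*

1. *If $W=x_3b$ on $\{x_3>0\}$ with $b\ne0$, then $|\operatorname{curl}W|=|b|\ge1$ there.*
2. *If $K_W=\{x_3\le0\}$, then $W$ is a wall flow.*

*Proof.* In case 1, incompressibility gives $b_3=0$, so $|\operatorname{curl}W|=|b|$. Let $\Phi_t(x)=x+t\chi(x)e_3$ with $0\le\chi\in C_c^\infty$. Transport $W^0=(x_3)_+b$ by the Piola formula
$$W^t\circ\Phi_t=\frac{\nabla\Phi_t\,W^0}{\det\nabla\Phi_t}.$$
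The field $W^t$ is divergence-free, and $\nabla W^t=b\otimes e_3+O(t)$ where $W^t\neq0$. Expanding as in (4.1), we get
$$J(W^t)-J(W^0)=t(|b|^2-1)\int_{\{x_3=0\}}\chi+O(t^2).$$
For $t>0$, the field $W^t+W1_{\{x_3<0\}}$ is a competitor for $W$. Thus $|b|\ge1$.

In case 2, boundary estimates give $|\nabla^2W|\le CL/R$ in $B_R^+$ for every $R$. So $W=(x_3)_+b$ with $b\neq0$. Both signs of $t$ are now allowed, and $|b|=1$. ∎

At a regular point, Lemmas 2 and 10 show that some rescalings of $u$ converge to a wall flow. Theorem 7 then applies. **This proves (b)**, and shows that the regular set is relatively open.

## 5. Erosion along a quadrature domain

The construction below is partial balayage; see Sakai [S].

Let $W\in\mathcal M(\kappa)$, let $B_{3\rho}(x_0)\subset\Omega$, and let $\psi$ be the uniform probability density on $B_\rho(x_0)$. Fix a small $\epsilon>0$. For small $m>0$, let $\zeta\geq0$ solve the obstacle problem
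$$\Delta\zeta=(m^{-1}1_K+\epsilon-\psi)1_O,\qquad O=\{\zeta>0\},$$
in a large ball with zero boundary values.

Comparison with the radial solution for $K=\emptyset$ shows that $O$ lies in the ball of volume $1/\epsilon$ about $x_0$. In $B_{3\rho}(x_0)$ we have $-\Delta\zeta\ge\psi-\epsilon$, so $O\supset B_{2\rho}(x_0)$ when $\epsilon$ is small. Since $|\Delta(m\zeta)|\le2$ for small $m$, Harnack's inequality gives
$$m\zeta\le C_1\operatorname{dist}(\cdot,O^c)^2,\qquad m|\nabla\zeta|\le C_1\operatorname{dist}(\cdot,O^c).\tag{5.1}$$

Every smooth subharmonic $h\in L^1(O)$ satisfies
$$h(x_0)\le\frac1m\int_{K\cap O}h+\epsilon\int_Oh.\tag{5.2}$$
To see this, take cutoffs $0\le\chi_j\le1$ in $C_c^\infty(O)$ that equal $1$ at distance more than $2/j$ from $O^c$ and satisfy $|\nabla^i\chi_j|\le Cj^i$. Then $\int h\,\Delta(\chi_j\zeta)\ge0$. By (5.1), the functions $\Delta(\chi_j\zeta)$ are bounded uniformly in $j$, so $\int_Oh\Delta\zeta\ge0$. Together with $h(x_0)\le\int\psi h$, this is (5.2).

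Put $m_*=|K\cap O|$. Taking $h=\pm1$ gives
$$m_*/m+\epsilon|O|=1.\tag{5.3}$$
Let $\omega_m$ be the curl of the Stokes replacement of $W$ in $O$. By (2.3),
$$\int_O|\omega_m-\omega|^2\le m_*+\kappa m_*^2.\tag{5.4}$$
In particular $\omega_m(x_0)\to\omega(x_0)$ as $m\to0$.

Now take $W=u$ and $h=|\omega_m|^2$ in (5.2). Since $\omega=0$ a.e. on $K$, the first term on the right is at most $1+\kappa_0m$. Letting $m\to0$ gives
$$|\omega(x_0)|^2\le1+\epsilon\int_{\mathbb R^3}|\omega|^2.$$
Letting $\epsilon\to0$ yields $|\omega|\le1$. At regular points $\nabla u=e\otimes\nu$ for a frame, so $|\omega|=1$ there. **This proves (d).**

## 6. Regular points are dense

**Proposition 11.** *Let $U\in\mathcal N(0)$ satisfy $|\omega_U|\le1$, with $K_U$ and $\Omega_U$ both nonempty. Let $\mathcal F$ be the closure of $\{U_{x,r}:x\in\mathbb R^3,\ r>0\}$ under locally uniform convergence. Then $\mathcal F$ contains a wall flow.*

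We first need a perimeter bound in the case of constant vorticity.

**Lemma 12.** *Let $W\in\mathcal M(0)$ with $K_W\neq\emptyset$, and let $B$ be a ball. If $G$ is a union of components of $\Omega\cap B$ on which $\omega$ is constant, then $G$ has locally finite perimeter in $B$.*

*Proof.* The field $W$ is harmonic in $G$ and vanishes on $\partial G\cap B$. Test the equation for $W_i$ with a cutoff function times the truncation of $W_i$ at the levels $\pm2Lt$. For $B'\Subset B$ this gives
$$\int_{G\cap B'\cap\{d<2t\}}|\nabla W|^2\le Ct.$$
Summing Lemma 3 over Whitney cubes, we get $|G\cap B''\cap\{d<t\}|\le Ct$ for $B''\Subset B'$ and small $t$. So the functions $\min(d/t,1)1_G$ are bounded in $BV(B'')$, and they converge to $1_G$. ∎

*Proof of Proposition 11.* Suppose that $\mathcal F$ contains no wall flow. The class $\mathcal F\subset\mathcal N(0)$ is closed under rescalings and limits. All its members satisfy $|\omega|\le a$, where $a=\sup_{\Omega_U}|\omega_U|\le1$.

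For $W\in\mathcal F$ write
$$s(y)=\operatorname{dist}(y,\Omega),\qquad\theta(B)=\frac{|K\cap B|}{|B|}.$$
A *mixed ball* is a ball $B_{4s(y)}(y)$ with $0<s(y)<\infty$. For a unit vector $\xi$, put $\omega^\xi=\omega+\xi1_K$. If $h$ is the curl of the Stokes replacement in $O$, then expanding the square and using (2.3) gives
$$\int_O|h-\omega^\xi|^2\le2\int_{K\cap O}(1-h\cdot\xi).\tag{6.1}$$

**Step 1.** *There is $c>0$ such that, for every $W\in\mathcal F$, unit vector $\xi$, mixed ball $B$ and harmonic field $h$ on $B$,*
$$\int_B|h-\omega^\xi|^2\ge c|B|.\tag{6.2}$$

Otherwise, Lemma 2 and (3.9) give $W\in\mathcal F$ with $s(0)=1$ for which some $\omega^\xi$ is harmonic in $B_4$. It equals $\xi$ on $B_1$, hence on $B_4$. So $\omega$ is constant on $\Omega\cap B_4$. By Lemma 12 and De Giorgi's theorem, $K_W$ blows up to a half-space at some point. Lemma 10 then puts a wall flow in $\mathcal F$, a contradiction.

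**Step 2.** *If $W\in\mathcal F$ and $K_W\ne\emptyset$, then $|\omega|<1$ in $\Omega_W$.*

Suppose that $\xi=\omega(x_0)$ is a unit vector, and use the construction of Section 5. Apply (5.2) to $h=\omega_m\cdot\xi$. Using $|\omega|\le1$ and (5.4), we get, as $m\to0$,
$$1\le\frac1m\int_{K\cap O}\omega_m\cdot\xi+\epsilon|O|+o(1).$$
By (5.3) and (6.1),
$$\int_O|\omega_m-\omega^\xi|^2=o(m).\tag{6.3}$$

We next check that $m_*\ge cm$ when $\epsilon$ is fixed small enough. Choose $R>3\rho$ with $|K\cap B_{R/2}(x_0)|>0$, and let $\mathcal G$ be the Green operator of $B_R(x_0)$. For small $\epsilon$ we have $\mathcal G(\psi-\epsilon)\ge c$ on $B_{R/2}(x_0)$. Moreover
$$\zeta\ge\mathcal G(\psi-\epsilon)-m^{-1}\mathcal G(1_{K\cap O}).$$
Integrate over $(K\setminus O)\cap B_{R/2}(x_0)$. There $\zeta=0$, and the measure of this set stays bounded below because $m_*\le m$. This gives $m_*\ge cm$.

Finally we find mixed balls inside $O$. Put $z=m\zeta$, so that $\Delta z\ge1$ in $K\cap O$. Start at any $y_0\in O\cap\operatorname{int}K$ and write $s_j=s(y_j)$. Stop if $z(y_j)\ge16C_1s_j^2$. Otherwise apply the maximum principle to $z-|y-y_j|^2/6$ in $O\cap B_{s_j/2}(y_j)$. It gives a point $y_{j+1}\in\partial B_{s_j/2}(y_j)$ with
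$$z(y_{j+1})\ge z(y_j)+s_j^2/24\ge(1+c)z(y_j).$$
Since $z$ is bounded, the process stops at some $y_n$. By (5.1), the mixed ball $B_{4s_n}(y_n)$ lies in $O$.

If $n\geq1$, we have $s_j^2\le24z(y_{j+1})$ for $j<n$, and $z(y_{n-1})\le Cs_{n-1}^2\le 4Cs_n^2$. The geometric growth of $z(y_j)$ then gives $|y_0-y_n|\le Cs_n$.

So fixed dilates of mixed balls contained in $O$ cover almost all of $K\cap O$. By Vitali's lemma, a disjoint family of these mixed balls has total volume at least $cm_*\ge cm$. Summing (6.2) over this family contradicts (6.3).

**Step 3.** *If $W\in\mathcal F$ and $K_W\ne\emptyset$, then $\omega$ is not constant on any component of $\Omega_W$.*

Suppose $\omega\equiv\omega_0$ on a component $G$. By Lemma 12, $G$ blows up at some point to a half-space, say $\Pi=\{x_3>0\}$. Let $W'\in\mathcal F$ be a corresponding blow-up of $W$.

The field $W1_G$ is $L$-Lipschitz, so $W'1_\Pi$ is too. Thus $W'=0$ on $\partial\Pi$. By Lemma 2, $\Pi\subset\Omega_{W'}$ and $\operatorname{curl}W'=\omega_0$ in $\Pi$. So $W'$ is harmonic in $\Pi$, and reflection and Liouville's theorem give $W'=x_3b$ there, with $b\ne0$. Lemma 10 yields $|\omega_0|\ge1$, contrary to Step 2.

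In particular $a>0$.

**Step 4: an extremal flow.** Choose $x_k\in\Omega_U$ with $\omega_U(x_k)\to a\xi$, where $|\xi|=1$. Rescale $U$ by the factor $d(x_k)$ about a nearest point of $K_U$, obtaining $U_k$ with $0\in K_{U_k}$.

For a limit $W$, the harmonic function $\omega_W\cdot\xi$ attains its maximum $a$ in $\Omega_W$. So $\omega_W=a\xi$ on a component, and Step 3 forces $K_W=\emptyset$. Therefore
$$1_{K_{U_k}}\to0\ \text{ in }L^1_{\rm loc},\qquad\omega_{U_k}\to a\xi\ \text{ in }L^2_{\rm loc}.$$

We now zoom in on the vanishing solid. Translate slightly so that $0\in\operatorname{int}K_{U_k}$, and let $s_k(\cdot)=\operatorname{dist}(\cdot,\Omega_{U_k})$. Put $\epsilon_k=2\sup_{B_2}\sqrt{s_k}$, which tends to $0$. Let $y_k$ maximize $\sqrt{s_k(y)}-\epsilon_k|y|$ on $\overline B_2$. Then $|y_k|<1/2$, $r_k:=s_k(y_k)>0$, and
$$s_k(y)\le2r_k+2\epsilon_k^2|y-y_k|^2\qquad(y\in B_1(y_k)).$$
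By (3.10), the solid density of $U_k$ satisfies
$$\theta(B_t(y_k))\le C(r_k/t+\epsilon_k^2t)^\gamma\qquad(t\le1).\tag{6.4}$$

For any member of $\mathcal F$ and concentric balls $B^j$ of radii $2^jr$, we have
$$\langle|\omega-a\xi|^2\rangle_{B^0}^{1/2}\le\langle|\omega-a\xi|^2\rangle_{B^n}^{1/2}+C\sum_{j=0}^n\theta(B^j)^{1/2}.\tag{6.5}$$
Indeed, (2.3) gives harmonic fields $h_j$ with $\langle|h_j-\omega|^2\rangle_{B^j}\le\theta(B^j)$. Sum the differences $h_j-h_{j+1}$, using that mean squares of harmonic fields increase with the radius.

Let $T\in\mathcal F$ be a limit of $(U_k)_{y_k,r_k}$. From now on $K$, $s$, $\omega$ and $\theta$ refer to $T$. We have $B_1\subset K$ and $s\le2$ everywhere. Hence $0<\theta(B_R)\le CR^{-\gamma}$. By (6.4) and (6.5), $\langle|\omega-a\xi|^2\rangle_{B_R}\le CR^{-\gamma}$ as well.

Since $R^{\gamma/2}\theta(B_R)\to0$, there are arbitrarily large $R$ such that $\theta(B_{\lambda R})\le\lambda^{-\gamma/2}\theta(B_R)$ for all $\lambda\ge1$. Apply (6.5) to $T$ and let $n\to\infty$. For these $R$ we obtain
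$$|K\cap B_{2R}|\le8|K\cap B_R|,\qquad\int_{B_{2R}}|\omega-a\xi|^2\le C|K\cap B_R|=o(R^3).\tag{6.6}$$

**Step 5: the case $a=1$.** Fix a large integer $N$, and let $R\to\infty$ through the radii in (6.6). Put $m=|K\cap B_R|$. Choose $R'\in[R+R/N,2R]$ such that the shell $B_{R'}\setminus B_{R'-R/N}$ meets $K$ in measure at most $8m/N$.

Let $h$ be the curl of the Stokes replacement in $B_{R'}$. By (2.3) and (6.6), $\int_{B_{R'}}|h-\xi|^2\le Cm=o(R^3)$. So $\sup_{B_{R'-R/N}}|h-\xi|\to0$. Using Cauchy–Schwarz on the shell, (6.1) gives
$$\int_{B_{R'}}|h-\omega^\xi|^2\le\big(o(1)+CN^{-1/2}\big)m.$$

On the other hand, the mixed balls centred in $B_R$ have radius at most $8$. They lie in $B_{R'}$ and cover almost all of $K\cap B_R$. Vitali's lemma and (6.2) bound the same integral below by $cm$. For $N$ large this is a contradiction.

**Step 6: the case $a<1$.** Put $g=a-\omega\cdot\xi\ge0$. It equals $a$ a.e. on $K$. In $\Omega$ it is harmonic, and positive by Step 3. Let $M(B)>0$ be its least median on a ball $B$. We claim that
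$$\theta(B)\le C\,M(B)^{5/2}\qquad\text{for every ball }B.\tag{6.7}$$
This finishes the proof. Indeed, (6.6) and Chebyshev's inequality give $M(B_R)^2\le C\theta(B_R)$. Then $\theta(B_R)\le C\theta(B_R)^{5/4}$, which is impossible because $0<\theta(B_R)\to0$.

To prove (6.7), note first that for each $\theta_0>0$,
$$\theta(2B)\ge\theta_0\quad\Longrightarrow\quad M(B)\ge c(\theta_0).\tag{6.8}$$
Otherwise a limit $W\in\mathcal F$ would have $K_W\ne\emptyset$ and $\omega_W\cdot\xi=a$ on a set of positive measure. The maximum principle would then contradict Step 3.

Next we find $\theta_0>0$ with the following property. If $\theta(B)>0$ and $\theta(2B)<\theta_0$, there is a ball $B'$ with
$$\frac{\theta(B')}{\theta(B)}\ge2+\Big(\frac{M(B')}{M(B)}\Big)^{5/2}.\tag{6.9}$$
Passing from $B$ to $B'$ at least doubles $\theta$ and does not decrease $\theta/M^{5/2}$. After finitely many steps (6.8) applies, and (6.7) follows.

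Suppose no such $\theta_0$ exists. Rescale counterexamples to $B=B_1$. We get fields $W_k\to W$ in $\mathcal F$, with associated $K_k,g_k,\theta_k,M_k$, and $B_2\subset\Omega_W$. Let $\Sigma$ be a Hausdorff limit of $K_k\cap\overline B_2$.

At $y\in\Sigma\cap B_2$ we have $W(y)=0$, so the linear field $x\mapsto\nabla W(y)x$ belongs to $\mathcal F$. It is nonzero by (3.9). It cannot have rank one, by Lemma 10 and $a<1$. So its rank is at least two, and $\Sigma$ is contained near $y$ in a smooth curve. Thus $\Sigma\cap B_2$ is polar.

The functions $g_k/M_k(B_1)$ are at most $1$ on half of $B_1$. By Harnack's inequality, a subsequence converges locally uniformly on the connected set $B_2\setminus\Sigma$ to a harmonic function $f\ge0$. Since $\Sigma\cap B_2$ is polar, $f\in L^{5/2}_{\rm loc}(B_2)$.

Cover $\Sigma\cap\overline B_1$ by finitely many balls $B^i$ of radius $\eta$, centred on this set and with bounded overlap. For large $k$ they cover $K_k\cap B_1$. Convergence almost everywhere gives
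$$\limsup_k\sum_i|B^i|\Big(2+\Big(\frac{M_k(B^i)}{M_k(B_1)}\Big)^{5/2}\Big)\le C\int_{\bigcup_iB^i}(1+f^{5/2}).$$
The right side tends to $0$ with $\eta$. On the other hand,
$$\sum_i|B^i|\,\frac{\theta_k(B^i)}{\theta_k(B_1)}\ge|B_1|.$$
So for small $\eta$ and large $k$, some $B^i$ satisfies (6.9). This contradiction proves (6.7) and the proposition. ∎

**Proof of Theorem 1(c).** Let $y_k\in\operatorname{int}K$ be any sequence with $s_k=\operatorname{dist}(y_k,\Omega)\to0$. A subsequence of $u_{y_k,s_k}$ converges to some $U\in\mathcal N(0)$. We have $B_1\subset K_U$, $\Omega_U\ne\emptyset$ by (3.9), and $|\omega_U|\le1$ by (d).

By Proposition 11, some fixed rescaling $U_{x,r}$ is as close as we wish to a wall flow on $B_1$. Theorem 7 then applies to $u_{y_k+s_kx,\;s_kr}$ for large $k$. It gives a regular piece of $\partial K$ of radius comparable to $s_k$, at distance $O(s_k)$ from $y_k$.

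Since the sequence was arbitrary, the uniform statement in (c) follows by contradiction. Every point of $\partial K$ is a limit of interior points of $K$, so the regular points are dense. ∎
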